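# The Factor Two in Approximating the Covering Radius of a Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the approximation of the covering radius of a lattice in the $\ell_p$ norm. A factor-2 approximation has an Arthur–Merlin protocol in every such norm, but $\Pi_2$-hardness has been known only for smaller factors. We prove that in the $\ell_1$ norm the problem is $\Pi_2$-hard for every constant factor below 2. The threshold for $\Pi_2$-hardness in this norm is therefore exactly 2, unless the polynomial hierarchy collapses. For every $1<p<\infty$ we give a protocol with a factor below 2. In the Euclidean norm, replacing nearest-point rounding by unbiased random rounding lowers the best known factor from $\sqrt3$ to $\sqrt2$.

## I. Introduction

$$
x\ \text{uniform modulo }L\ \longrightarrow\ \boxed{\ \text{prover}\ }\ \longrightarrow\ a\in L\ \longrightarrow\ \boxed{\ \|x-a\|\le d\,?\ }
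$$

*Fig. 1. The random-point test for the claim that $L$ has covering radius at most $d$.*

In the test of Fig. 1, a verifier draws a random point and asks a prover for a nearby point of a lattice $L$. Modulo $L$, any point $v$ is the sum of the two uniformly distributed points $x$ and $v-x$. If the prover succeeds more than half of the time, the triangle inequality therefore shows that the covering radius is at most $2d$. This argument of Guruswami, Micciancio and Regev [1] places the factor-2 approximation problem in $\mathsf{AM}$. The natural description of the problem, "for every point there is a close lattice point", is instead a $\Pi_2$ statement. We ask at which factor the complexity changes.

Haviv and Regev [2] proved $\Pi_2$-hardness for factors below $3/2$ in $\ell_\infty$, and for some factor above 1 when $p$ is sufficiently large. Building on work of Manurangsi [3], Bennett and Ly [4] proved $\mathsf{NP}$-hardness with factors below $9/8$ for $p>35.31\ldots$. Vallentin [5] recently treated the Euclidean problem by a reduction from quantified 3-SAT. We know of no earlier hardness result for $p=1$. Determining the factors at which the problem is $\Pi_2$-hard is part of the central open question of [4].

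The closest work on protocols is [6] and [7]. Haviv, Lyubashevsky and Regev [6] analyzed the test of Fig. 1 in $\ell_p$ norms and conjectured that its Euclidean factor is $\sqrt3$. Magazinov [7] proved the conjecture. The lattice $\mathbb Z^n$ shows that this test cannot do better.

We settle the $\Pi_2$-hardness question for $p=1$, where hardness extends to every factor below 2. We also show that no other finite $p$ behaves in this way, and we pass the $\sqrt3$ barrier for $p=2$. The results turn on how the rounding errors of $x$ and $v-x$ add. In Euclidean space the prover can make one error a centered random vector, so that squared errors add. In $\ell_1$ the loss in the triangle inequality cannot be avoided by any protocol, unless the hierarchy collapses.

### A. Organization

Section II defines the problem and states the results we cite. Section III gives the reduction and the protocols. Section IV works out two examples, and Section V explains why hardness for codes does not transfer directly. The remaining proofs are in the Appendix.

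## II. Preliminaries

### A. Notation and Conventions

For a lattice $L$ and a norm, let $\operatorname{dist}(x)=\min_{a\in L}\|x-a\|$. The covering radius is
$$\mu(L)=\max_{x\in\operatorname{span}L}\operatorname{dist}(x).$$
We write $\mu_p$ when the norm is $\ell_p$. The exponent $p$ is a fixed rational number. Approximation factors are constants, and reductions are deterministic, many-one and polynomial-time.

### B. Problem Setting

**Definition 1.** An instance of $\gamma\text{-GapCRP}_p$ is a rational basis of a lattice $L$ and a rational $d>0$. It is a YES instance if $\mu_p(L)\le d$ and a NO instance if $\mu_p(L)>\gamma d$.

If a $\Pi_2$-hard promise problem lies in $\mathsf{AM}$, then $\mathsf{coNP}\subseteq\mathsf{AM}$ and the polynomial hierarchy collapses [8].

### C. Prior Results

**Theorem 1** ([1]). *For every $p$, $2\text{-GapCRP}_p\in\mathsf{AM}$.*

**Theorem 2** ([9]). *There are constants $B$ and $\varepsilon_0>0$ for which the following problem is $\Pi_2$-hard. The input is a 3-CNF formula $\varphi$ with universal and existential variables, each occurring at most $B$ times.*

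- *YES: every assignment to the universal variables extends to a satisfying assignment.*
- *NO: some assignment $\xi$ to the universal variables has the property that each of its extensions violates at least an $\varepsilon_0$ fraction of the clauses.*

By repeating literals and enlarging $B$, we assume that each clause has exactly three occurrences of variables. Let $V$ be the set of variables that occur and $\Omega$ the set of occurrences.

**Theorem 3** ([10]). *If a two-prover game has value at most $1-\delta$ and answer sets of size at most $s$, then its $t$-fold parallel repetition has value at most $2^{-ct}$, where $c=c(\delta,s)>0$.*

We apply this to the following game. An *edge* is an element of $\Omega^t$. Its two *questions* are its tuple of clauses, sent to player 0, and its tuple of variables, sent to player 1. Player 0 answers with a satisfying assignment for each clause separately. Player 1 answers with $t$ bits. Either answer assigns bits to the $t$ occurrences of the edge, and we call this string in $\{0,1\}^t$ the *color* it gives the edge.

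In the game $\mathcal G_\xi^t$ the edge is uniform. The players win if their colors are equal and agree with $\xi$ at all occurrences of universal variables. For $\xi$ as in the NO case, $\mathcal G^1_\xi$ has value at most $1-\varepsilon_0/3$. Hence
$$\operatorname{val}(\mathcal G^t_\xi)\le 2^{-ct}\tag{1}$$
for an absolute constant $c>0$.

## III. Main Results

### A. Hardness in the $\ell_1$ Norm

**Theorem 4.** *For every $1\le\gamma<2$, $\gamma\text{-GapCRP}_1$ is $\Pi_2$-hard, even for full-rank lattices.*

We first build a lattice together with a norm of our own choosing. Call a rational polytope $P=-P\subset\mathbb R^n$ with a positive rational *price* a *tile*. A finite family of tiles spanning $\mathbb R^n$ defines the norm
$$
\|z\|=\min\Big\{\sum_P w_P\operatorname{price}(P):\ w_P\ge0,\ z\in\sum_P w_PP\Big\}.\tag{2}
$$
We call $w_P$ the *weight* of $P$. The next lemma uses the classical fact that polyhedral normed spaces are quotients of $\ell_1$.

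**Lemma 1.** *Given a full-rank rational lattice $\Lambda\subset\mathbb R^n$, the prices and vertices of the tiles, and a rational $\delta>0$, one can compute in polynomial time a full-rank rational lattice $L$ with*
$$\mu(\Lambda)\le\mu_1(L)\le\mu(\Lambda)+\delta,$$
*where $\mu(\Lambda)$ refers to the norm (2).*

The idea of the construction is as follows. Coordinates are grouped into cells. A target can double the cost of a cell, and changing the parity of a special coordinate, called a switch, repairs it. A list-size bound for the Hadamard code ensures that only a small fraction of the cells ever need repair. The positions of these cells can nevertheless encode an assignment to the universal variables. Sets of cells that encode nothing are cheap to repair. Sets that encode an assignment are cheap to repair only if the assignment extends to satisfy most of $\varphi$. This last step uses partition systems in the manner of Lund and Yannakakis [11].

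**Constants.** Choose the following in order. They depend only on $\gamma$.

1. Let $\varepsilon$ be the reciprocal of a positive integer, with $2-8\varepsilon>\gamma(1+7\varepsilon)$. Put $h=2/\varepsilon^3$.
2. Let $\eta$ be the reciprocal of a positive integer, with $\eta<\varepsilon^32^{-h-1}$.
3. Put $R=1/(\varepsilon^2\eta)$, $\theta=\eta/2$ and $D=R/\theta$. Let $Q=2^k\ge D$ and $\Gamma=\mathbb F_2^k$.
4. Take an integer $t$ with $2^{-ct}\le\varepsilon^7/4$, for the constant $c$ of (1).
5. Take an integer $r\ge t^2R^3/(\theta\varepsilon^2)$, and put $K=r+t$.

**Views.** A *view* is a pair $\iota=(T,\sigma)$, where $T\in\Omega^K$ and $\sigma$ is a permutation of $\{1,\dots,K\}$. There are $N=K!\,|\Omega|^K$ views.

The *seed* of $\iota$ is the tuple in $V^r$ of the variables at $T_{\sigma(1)},\dots,T_{\sigma(r)}$. Its *edge* is $(T_{\sigma(r+1)},\dots,T_{\sigma(K)})$, whose questions we denote by $v_0(\iota)$ and $v_1(\iota)$. Let $N_S$ be the number of views with seed $S$. Among these views the edge is uniformly distributed, and $N_S\ge K!\ge1/\theta$.

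**Types and slabs.** A *type* is a string $a\in\{0,1\}^K$. At a view $(T,\sigma)$ it has *prefix* $(a_{\sigma(1)},\dots,a_{\sigma(r)})$ and *suffix* $(a_{\sigma(r+1)},\dots,a_{\sigma(K)})$. A color *fits* $a$ at that view if it agrees with the suffix wherever the edge has a universal variable.

Let $J=\Gamma^{\{0,1\}^K}$. For a type $a$ and $c\in\Gamma$, the set
$$\ell(a,c)=\{j\in J:j_a=c\}$$
is a *slab* of type $a$. A slab has density $1/Q$ in $J$. Two slabs of different types meet in a $1/Q$ fraction of each. The prefix and suffix of a pair $(\iota,\ell)$ are those of the type of $\ell$ at $\iota$.

**The lattice.** A *cell* is a triple $(\iota,j,\chi)$, where $\iota=(T,\sigma)$ is a view, $j\in J$, and $\chi:\{0,1\}^t\to\{0,1\}$ is any function. We say that the cell is *over* $T$, and that it *lies in* a slab $\ell$ if $j\in\ell$. Each cell has its own coordinates:

- a *block* of $Q$ coordinates indexed by $\omega\in\Gamma$;
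- one *switch* for each color $\beta\in\{0,1\}^t$, and one further switch denoted $*$.

The lattice $\Lambda$ consists of the integer vectors $z$ for which there are $c_T\in\Gamma$, one for each $T$, such that every cell over $T$ satisfies
$$
z_\omega\equiv\langle c_T,\omega\rangle+z_*+\sum_\beta z_\beta\pmod 2\qquad\text{for all }\omega\in\Gamma.\tag{3}
$$
It contains all even vectors, so it has full rank. A basis can be found by linear algebra over $\mathbb F_2$.

**The tiles.** Each view $\iota$ has a *base tile* of price 1. It consists of the vectors supported on the cells of $\iota$ in which every block has mean absolute value at most $(1+\varepsilon)/2$ and every switch has absolute value at most $1/2$.

Each remaining tile is a cube $[-\tfrac12,\tfrac12]^Z$ on a set $Z$ of switches, which the tile is said to *hold*. We include one tile for each choice of the data below.

- **Sparse tiles**, of price $\varepsilon K!$. Choose $T$ and a set of cells over $T$ that contains, for every slab, at most an $\eta$ fraction of the cells over $T$ lying in that slab. The tile holds the $*$ switches of the chosen cells.

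- **Mixed tiles**, of price $\varepsilon/\theta$. Choose at most $D$ pairs $(\iota,\ell)$ with a common seed and pairwise distinct prefixes. For each pair, the tile holds the $*$ switches of the cells of $\iota$ lying in $\ell$.

- **Proof tiles** at $(S,i,v)$, where $S$ is a seed and $v$ is a question to player $i\in\{0,1\}$. The price is $\varepsilon\nu$, where $\nu$ is the number of views $\iota$ with seed $S$ and $v_i(\iota)=v$. Choose an answer $\lambda_\alpha$ to $v$ for every $\alpha\in\{0,1\}^r$, and at most $R$ slabs for each of these $\nu$ views. For such a view $\iota$, the tile holds switch $\beta$ of the cell $(\iota,j,\chi)$ when both of the following hold:
  1. $\chi(\beta)=i$;
  2. some slab chosen for $\iota$, say of type $a$ and prefix $\alpha$, contains $j$, the answer $\lambda_\alpha$ gives the edge of $\iota$ the color $\beta$, and $\beta$ fits $a$.

Since $\nu\le K!\,B^r\max(3,B)^t$, every tile involves boundedly many coordinates and has boundedly many vertices. There are polynomially many tiles, and the base tiles span the space. Thus Lemma 1 applies.

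For completeness we need to read assignments out of arbitrary lists of slabs. The next lemma does this by conditioning on a random prefix, a device that goes back to Feige and Kilian [12].

**Lemma 2.** *Suppose each $T$ has a list of at most $R$ slabs. Call $(\iota,\ell)$ listed if $\iota=(T,\sigma)$ and $\ell$ is on the list of $T$. Call $\alpha$ frequent for $S$ if more than $\theta N_S$ listed pairs have seed $S$ and prefix $\alpha$.*

*Then there are maps $g_{S,\alpha}:V\to\{0,1\}$ such that all but $\varepsilon N$ views $\iota$ have the following property. If $(\iota,\ell)$ is listed, with seed $S$ and frequent prefix $\alpha$, then its suffix is obtained by applying $g_{S,\alpha}$ to each entry of $v_1(\iota)$.*

**Proposition 1.** *If $\varphi$ is a YES instance, then $\mu(\Lambda)\le(1+6\varepsilon)N$.*

*Proof.* Fix a real target $\tau$.

*Step 1: few cells need repair.* In a given cell, round each switch of $\tau$ to a nearest integer, and let $\pi$ be the parity of the sum of these integers. If $c_T=c$, the least mean absolute error on the block permitted by (3) is
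$$
f(c)=\frac1Q\sum_\omega\operatorname{dist}(\tau_\omega-\pi-\langle c,\omega\rangle,\,2\mathbb Z)=\frac12+\frac1Q\sum_\omega b_\omega(-1)^{\langle c,\omega\rangle}.
$$
Here $b_\omega=\operatorname{dist}(\tau_\omega-\pi,2\mathbb Z)-\frac12\in[-\frac12,\frac12]$, and we used $\operatorname{dist}(s+1,2\mathbb Z)=1-\operatorname{dist}(s,2\mathbb Z)$.

By Parseval's identity, $\sum_c(f(c)-\frac12)^2\le\frac14$. So $f(c)>(1+\varepsilon)/2$ for at most $\varepsilon^{-2}$ values of $c$. By averaging, choose each $c_T$ so that at most a $1/(\varepsilon^2Q)$ fraction of the cells over $T$ have $f(c_T)>(1+\varepsilon)/2$. Call these cells *bad*.

To repair a bad cell, take any one of its switches and round it instead to a nearest integer of the opposite parity. The error on that switch is at most 1, and the block error becomes $1-f(c_T)<\frac12$.

Give every base tile weight 1, which absorbs half of the error on each altered switch. It remains to select further tiles, each with weight 1, so that every bad cell has a switch held by one of them. A second copy of the base tile of a view serves the same purpose for all cells of that view.

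*Step 2: extracting slabs.* Fix $T$. While the remaining bad cells over $T$ fill more than an $\eta$ fraction of the cells over $T$ in some slab, add that slab to the list of $T$ and discard its cells. Each step discards bad cells amounting to more than an $\eta/Q$ fraction of all cells over $T$, so the list has at most $R$ slabs. The bad cells left over define a sparse tile. These tiles have total price $\varepsilon N$.

We must still serve the cells of $\iota$ lying in $\ell$, for every listed pair $(\iota,\ell)$.

*Step 3: prefixes that are not frequent.* Fix a seed $S$. Sort its listed pairs with non-frequent prefixes by prefix, and deal them cyclically into $\lceil\theta N_S\rceil$ groups. No prefix occurs more than $\theta N_S$ times, so the prefixes within a group are distinct. There are at most $RN_S$ pairs, so each group has at most $R/\theta=D$ members. Each group therefore defines a mixed tile. Since $\lceil\theta N_S\rceil\le2\theta N_S$, the total price over all seeds is at most $2\varepsilon N$.

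*Step 4: frequent prefixes.* Apply Lemma 2 and add a second base tile for each exceptional view, at total price at most $\varepsilon N$.

For each $(S,\alpha)$, let $\psi_{S,\alpha}$ be a satisfying assignment that agrees with $g_{S,\alpha}$ on the universal variables. At each $(S,i,v)$ select the proof tile whose answer $\lambda_\alpha$ is read from $\psi_{S,\alpha}$ and whose slabs are the listed ones. These tiles have total price $2\varepsilon N$.

Let $\iota$ be a non-exceptional view with seed $S$, and let $(\iota,\ell)$ be listed with frequent prefix $\alpha$. The two answers read from $\psi_{S,\alpha}$ give the edge the same color $\beta$. By Lemma 2, $\beta$ fits the type of $\ell$. So for every cell $(\iota,j,\chi)$ with $j\in\ell$, switch $\beta$ is held by the selected tile of player $\chi(\beta)$.

All bad cells are now served, and the total price is at most $N(1+\varepsilon+2\varepsilon+\varepsilon+2\varepsilon)$. ∎

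**Proposition 2.** *If $\varphi$ is a NO instance, then $\mu(\Lambda)\ge(2-8\varepsilon)N$.*

*Proof.* Let $\xi$ be as in Theorem 2. For each $T$, let $a_T$ be the type that records $\xi$ at occurrences of universal variables and is 0 elsewhere. The prefix of $a_T$ at a view $(T,\sigma)$ depends only on its seed $S$. Denote it by $\alpha_S$.

Define the integer target $\tau$ to be 0 on all switches. On the block of a cell $(\iota,j,\chi)$ over $T$, put
$$\tau_\omega=1+\langle j_{a_T},\omega\rangle,$$
where the inner product is read in $\{0,1\}$.

Let $z\in\Lambda$ have parameters $c_T$. Call a cell over $T$ *true* if it lies in $\ell(a_T,c_T)$. By (3), in each true cell either $\tau-z$ has a nonzero integer on some switch, or it is odd on the entire block.

Suppose $\tau-z\in\sum_Pw_PP$. We may assume that the total price is at most $2N$, since otherwise there is nothing to prove.

*Step 1: cheap views need switches.* Call a view *cheap* if its base tile has weight at most $2-2\varepsilon$. In a cheap view, each block of $\tau-z$ has mean absolute value at most $1-\varepsilon^2$. So each true cell has a switch with error at least 1, of which the base tile supplies at most $1-\varepsilon$. Consequently,

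$$\text{each true cell of a cheap view has a switch held by tiles of total weight at least }2\varepsilon.\tag{4}$$

*Step 2: discarding atypical views.* Say that a tile *strays* on a true cell $(\iota,j,\chi)$ over $T$ in either of two cases:

- it is sparse or mixed, and it holds the $*$ switch of the cell;
- it is a proof tile that has chosen for $\iota$ a slab containing $j$ whose type is not $a_T$.

For a fixed tile, sum over all views the fraction of the true cells of the view on which the tile strays. For a sparse tile the sum is at most $\eta K!$, by definition. For a mixed tile with seed $S$ it is at most $1+D/Q\le2$, because at most one of its pairs has prefix $\alpha_S$ and every other pair has the wrong type. For a proof tile it is at most $\nu R/Q\le\eta\nu$. In all three cases the sum is at most $\eta/\varepsilon$ times the price.

Let $u(\iota)$ be the total weight of straying tiles, averaged over the true cells of $\iota$. Let $W_i(\iota)$ be the total weight of the proof tiles at $(S,i,v_i(\iota))$, where $S$ is the seed of $\iota$. Then
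$$
\sum_\iota u(\iota)\le\frac{2\eta N}{\varepsilon},\qquad\sum_\iota\big(W_0(\iota)+W_1(\iota)\big)\le\frac{2N}{\varepsilon}.
$$
By Markov's inequality, all but $2\varepsilon N$ views are *typical*, meaning that
$$
u(\iota)\le2\eta/\varepsilon^2,\qquad W_0(\iota)+W_1(\iota)\le2/\varepsilon^2.\tag{5}
$$

*Step 3: a common color.* Fix a cheap typical view $\iota=(T,\sigma)$ with seed $S$. Let $m_i(\beta)$ be the total weight of the proof tiles at $(S,i,v_i(\iota))$ whose answer $\lambda_{\alpha_S}$ gives the edge the color $\beta$. Put
$$H_i=\{\beta:\ \beta\text{ fits }a_T,\ m_i(\beta)\ge\varepsilon\}.$$
By (5), $|H_0|+|H_1|\le h$. We claim that $H_0\cap H_1\ne\emptyset$.

Suppose not. Then at least a $2^{-h}$ fraction of the functions $\chi$ equal 1 on $H_0$ and 0 on $H_1$. Take a true cell with such a $\chi$, and the switch supplied by (4).

If the switch is $*$, every tile holding it strays. Otherwise it is a color $\beta$. With $i=\chi(\beta)$, we have $\beta\notin H_i$, and only proof tiles of player $i$ hold the switch. If such a tile does not stray, it holds the switch through a slab of type $a_T$. In that case $\beta$ fits $a_T$ and the tile is counted in $m_i(\beta)$. Hence the non-straying tiles holding the switch have total weight less than $\varepsilon$.

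In both cases the straying weight on the cell is at least $\varepsilon$. Thus $u(\iota)\ge\varepsilon2^{-h}>2\eta/\varepsilon^2$, contrary to (5). This proves the claim.

*Step 4: a strategy for the game.* Fix a seed $S$. On question $v$, player $i$ independently draws a proof tile at $(S,i,v)$ with probability proportional to its weight, and answers $\lambda_{\alpha_S}$. If all these weights vanish, the answer is arbitrary.

On the edge of a cheap typical view with seed $S$, fix $\beta\in H_0\cap H_1$. Each player produces $\beta$ with probability at least $\varepsilon/(2/\varepsilon^2)=\varepsilon^3/2$. Since $\beta$ fits $a_T$, the players win $\mathcal G_\xi^t$ on this edge with probability at least $\varepsilon^6/4$.

The edge is uniform among the views with seed $S$, and the game has value at most $\varepsilon^7/4$. So at most $\varepsilon N_S$ of these views are cheap and typical.

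Altogether at most $3\varepsilon N$ views are cheap. The base tiles alone therefore cost at least
$$(2-2\varepsilon)(1-3\varepsilon)N\ge(2-8\varepsilon)N.\qquad∎$$

*Proof of Theorem 4.* Apply Lemma 1 to $\Lambda$ with $\delta=\varepsilon N$, and output $L$ and $d=(1+7\varepsilon)N$. If $\varphi$ is a YES instance, Proposition 1 gives $\mu_1(L)\le d$. If it is a NO instance, Proposition 2 gives $\mu_1(L)\ge(2-8\varepsilon)N>\gamma d$. ∎

Together with Theorem 1, this locates the threshold.

**Corollary 1.** *Unless the polynomial hierarchy collapses, $\gamma\text{-GapCRP}_1$ is $\Pi_2$-hard if and only if $\gamma<2$.*

### B. Protocols for $p>1$

In the Euclidean norm we ask the prover for a random lattice point whose mean is the challenge. For $x\in\operatorname{span}L$, define
$$
\Delta(x)=\inf\big\{\mathbb E\|A-x\|_2^2:\ A\in L\text{ takes finitely many values},\ \mathbb EA=x\big\}.
$$
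This is the dual quantization error of Pagès and Wilbertz [13]. It is $L$-periodic, and $\operatorname{dist}(x)^2\le\Delta(x)$. A standard property of Delaunay cells shows that an honest prover can meet the stronger demand.

**Lemma 3.** *Let $L$ have rank $n$. Every $x\in\operatorname{span}L$ is the mean of a random $A\in L$ with $\mathbb E\|A-x\|_2^2\le\mu_2(L)^2$. One can take $A$ supported on at most $n+1$ affinely independent points, all within $2\mu_2(L)$ of $x$.*

**Theorem 5.** $\sqrt2\text{-GapCRP}_2\in\mathsf{AM}$.

*Proof.* If $\mathbb EA=x$ and $b\in L$ is nearest to $y$, the cross term vanishes in
$$\mathbb E\|x+y-A-b\|_2^2=\mathbb E\|x-A\|_2^2+\|y-b\|_2^2.$$
Therefore
$$
\operatorname{dist}(x+y)^2\le\Delta(x)+\operatorname{dist}(y)^2\le\Delta(x)+\Delta(y).\tag{6}
$$

Let $b_1,\dots,b_n$ be the basis, and let $M$ be a power of 2 with polynomially many bits, specified below. Arthur sends $x=\frac1M\sum_iu_ib_i$, with the $u_i$ independent and uniform in $\{0,\dots,M-1\}$. Merlin returns at most $n+1$ lattice points with rational probabilities. Arthur accepts if their mean is $x$ and their mean squared distance from $x$ is at most $d^2$.

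On a YES instance, Lemma 3 provides an accepted answer. Its points have polynomial bit length because they lie within $2d$ of $x$. So do its probabilities, which form the unique solution of a rational linear system.

Now suppose that $\mu:=\mu_2(L)>\sqrt2d$. The number $\mu$ is the length of a vertex $y$ of the Voronoi cell. This vertex is determined in $\operatorname{span}L$ by $n$ equations $2\langle y,a\rangle=\|a\|_2^2$, with $a\in L$ and $\|a\|_2\le2\mu\le\sum_i\|b_i\|_2$. So $\mu^2$ is a rational number of polynomial bit length, and $\mu^2-2d^2\ge2^{-\mathrm{poly}}$. We can thus fix $M$, depending only on the input length, so that $(1-1/M)\mu>\sqrt2d$.

The lattice $L/M$ has covering radius $\mu/M$, so some $v\in L/M$ has $\operatorname{dist}(v)>\sqrt2d$. By (6), $\Delta(x)$ and $\Delta(v-x)$ cannot both be at most $d^2$. Both $x$ and $v-x$ are uniform in $(L/M)/L$, so Arthur accepts with probability at most $1/2$. Repetition reduces the error. ∎

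For other exponents, the test of Fig. 1 already beats the factor 2. At $p=2$ the following bound is that of [6], [7].

**Theorem 6.** *Let $1<p<\infty$ and $\rho=\max\{p,p/(p-1)\}$. Then $\gamma\text{-GapCRP}_p\in\mathsf{AM}$ for every $\gamma>(2^\rho-1)^{1/\rho}$.*

**Corollary 2.** *Unless the polynomial hierarchy collapses, $p=1$ is the only finite exponent for which $\gamma\text{-GapCRP}_p$ is $\Pi_2$-hard for all $\gamma<2$.*

## IV. Special Cases

**Example 1** ($\mathbb Z^n$ in $\ell_1$). The covering radius is $n/2$, while a random point has mean distance $n/4$. Put $v=(\frac12,\dots,\frac12)$. The distances from any point to $\mathbb Z^n$ and to $\mathbb Z^n+v$ sum to $n/2$. Adjoining $v$ to the lattice therefore halves the covering radius. Up to scaling, changing the parity of a switch has this effect on a block in (3).

**Example 2** ($\mathbb Z^n$ in $\ell_2$). Here $\mu_2^2=n/4$. For $x\in[0,1]^n$ and the same $v$,
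$$
\Delta(x)=\sum_ix_i(1-x_i),\qquad\operatorname{dist}(v-x)^2=\sum_i(\tfrac12-x_i)^2.
$$
These sum to $n/4$, so the first inequality in (6) is an equality at $y=v-x$. The squared distance of a random point concentrates at $n/12$, which is why the test of Fig. 1 stops at $\sqrt3$. The quantity $\Delta(x)$ concentrates at $n/6$.

## V. Comparison with the Covering Radius of Codes

The covering radius of a linear code is $\Pi_2$-hard to approximate within some constant [1]. Since $\ell_1$ extends the Hamming metric, one might try to transfer hardness from a binary code $C$ to the lattice $C+2\mathbb Z^n$.

This fails because targets may be real. Suppose that no coordinate of $C$ is identically zero. Averaging over codewords shows that every target is within $\ell_1$ distance $n/2$ of the lattice, and the target $(\frac12,\dots,\frac12)$ attains this distance. The covering radius thus carries no information about $C$.

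Our lattice $\Lambda$ also has the form $C+2\mathbb Z^n$, but its norm is designed for real targets. Rounding a generic target costs about $N$. In a YES instance, the same base tiles and a few inexpensive additional tiles handle every target.

## VI. Conclusion and Future Work

Unless the polynomial hierarchy collapses, the threshold for $\Pi_2$-hardness of the lattice covering radius problem is exactly 2 in the $\ell_1$ norm. Under the same assumption it is below 2 for $1<p<\infty$, and at most $\sqrt2$ for $p=2$.

We have not determined the threshold for any $p>1$. In particular, we do not know whether $\sqrt2$ is optimal in the Euclidean norm. Our results also leave open whether the problem is $\mathsf{NP}$-hard at factors for which it lies in $\mathsf{AM}$.

## Appendix: Deferred Proofs

*Proof of Lemma 1.* Let $G$ be the $n\times m$ matrix whose columns are the vertices of the tiles, each divided by the price of its tile. Since tiles are symmetric and convex, (2) becomes
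$$\|z\|=\min\{\|u\|_1:Gu=z\}.$$
Compute a rational right inverse $G^+$ and a rational basis $k_1,\dots,k_{m-n}$ of $\ker G$, scaled so that $\sum_i\|k_i\|_1\le\delta$. Put
$$L=G^+\Lambda+\sum_i\mathbb Zk_i.$$
This is a full-rank lattice in $\mathbb R^m$. The map $G$ is onto, does not increase norms, and sends $L$ to $\Lambda$. Hence $\mu(\Lambda)\le\mu_1(L)$.

Conversely, let $u\in\mathbb R^m$. Write $Gu=z+Gu'$ with $z\in\Lambda$ and $\|u'\|_1\le\mu(\Lambda)$. Then $u-G^+z-u'$ lies in $\ker G$, so it is within $\delta$ of $\sum_i\mathbb Zk_i$. ∎

*Proof of Lemma 2.* Choose $\iota=(T,\sigma)$ uniformly. Let $y\in V^{r+1}$ be the tuple of variables at $T_{\sigma(1)},\dots,T_{\sigma(r+1)}$. For $b\in\{0,1\}^{r+1}$, let $q(y,b)$ be the conditional expectation, given $y$, of the number of slabs on the list of $T$ whose type $a$ satisfies $(a_{\sigma(1)},\dots,a_{\sigma(r+1)})=b$.

We have $\sum_bq(y,b)\le R$. Writing $b^{(i)}$ for $b$ with bit $i$ flipped, it follows that
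$$\sum_{i=1}^{r+1}\sum_bq(y,b)\,q(y,b^{(i)})\le R^2.$$
Because $\sigma$ is uniform, $q$ is invariant under simultaneous permutations of $y$ and $b$. The entries of $y$ are i.i.d. So all $r+1$ terms of the outer sum have the same expectation, and
$$
\mathbb E\sum_{\alpha\in\{0,1\}^r}q(y,\alpha0)\,q(y,\alpha1)\le R^2/r.\tag{7}
$$

For $s\in V$, define $g_{S,\alpha}(s)$ to be a bit $b$ maximizing $q((S,s),\alpha b)$. Consider the listed pairs at $\iota$ with a frequent prefix $\alpha$ whose first suffix bit differs from $g_{S,\alpha}(y_{r+1})$, where $S=(y_1,\dots,y_r)$. Their expected number is
$$
\mathbb E\sum_{\alpha\text{ frequent}}\min_{b\in\{0,1\}}q(y,\alpha b)\le\mathbb E\sum_{\alpha\text{ frequent}}\sqrt{q(y,\alpha0)\,q(y,\alpha1)}\le\sqrt{\frac R\theta\cdot\frac{R^2}r}.
$$
The last step uses the Cauchy–Schwarz inequality, (7), and the fact that a seed has at most $R/\theta$ frequent prefixes.

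Permuting the last $t$ positions of $\sigma$ preserves seeds and prefixes, so the same bound holds for each suffix bit. The fraction of exceptional views is therefore at most $t\sqrt{R^3/(\theta r)}\le\varepsilon$. ∎

*Proof of Lemma 3.* On $\operatorname{span}L$ consider
$$
F(c)=\operatorname{dist}(c)^2-\|c-x\|_2^2=\min_{a\in L}\big(\|a-x\|_2^2-2\langle a-x,c-x\rangle\big).
$$
This function is continuous and tends to $-\infty$ at infinity, so it attains its maximum at some $c$. Near $c$, the minimum is attained within the finite set $Y$ of lattice points nearest to $c$.

If $x\notin\operatorname{conv}Y$, there is a direction $u$ with $\langle a-x,u\rangle<0$ for all $a\in Y$. Moving $c$ slightly along $u$ would increase $F$. Hence $x\in\operatorname{conv}Y$. By Carathéodory's theorem, $x=\mathbb EA$ for some $A$ supported on affinely independent points of $Y$.

Averaging the affine expressions over $A$ gives $\mathbb E\|A-x\|_2^2=F(c)\le\mu_2(L)^2$. Finally, $F(c)\ge F(x)\ge0$ implies $\|c-x\|_2\le\mu_2(L)$. So every point of $Y$ is within $2\mu_2(L)$ of $x$. ∎

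*Proof of Theorem 6.* Clarkson's inequalities [14], together with the power mean inequality when $p<2$, give
$$
\|e+e'\|_p^\rho+\|e-e'\|_p^\rho\le2^{\rho-1}\big(\|e\|_p^\rho+\|e'\|_p^\rho\big).\tag{8}
$$
Fix an odd constant $M$ such that $\gamma'=\gamma(M-1)/(M+1)$ still exceeds $(2^\rho-1)^{1/\rho}$. Arthur draws $x$ uniformly from $(L/M)/L$, up to a negligible sampling error, and Merlin returns a lattice point. Arthur evaluates its distance from $x$ accurately enough to accept if it is at most $d$ and to reject if it exceeds $d'=(1+1/M)d$. YES instances are always accepted.

On a NO instance, let $v\in L/M$ be farthest from $L$, and put $\mu'=\operatorname{dist}(v)$. Then $\mu'\ge(1-1/M)\mu_p(L)>\gamma'd'$.

Let $e$ and $e'$ be shortest representatives of $x$ and $v-x$ modulo $L$. Then $e+e'\equiv v$ and $e-e'\equiv2x-v$. Since $M$ is odd, each of $x$, $v-x$ and $2x-v$ is uniform. With $m=\mathbb E\operatorname{dist}(x)^\rho$, taking expectations in (8) yields
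$$\mu'^\rho+m\le2^\rho m.$$
As $\operatorname{dist}(x)\le\mu'$ always,
$$
\Pr[\operatorname{dist}(x)>d']\ge\frac{m-d'^\rho}{\mu'^\rho}\ge\frac1{2^\rho-1}-\gamma'^{-\rho}>0.
$$
This lower bound is a constant, so a constant number of parallel repetitions completes the protocol. ∎
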